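\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}

\begin{document}

\begin{abstract}
We consider the defocusing equation $u_{tt}-\Delta u+Vu+|u|^{p-1}u=0$ in the plane, with $p>5$ and a decaying potential $V$. The operator $-\Delta+V$ may have any number of negative eigenvalues, and no symmetry or smallness is assumed. For an open and dense set of potentials, every finite energy solution converges to a single steady state inside the light cone and to a free wave near the cone. If the energy density of the data has a finite moment of order greater than one, then the solution is the sum of the steady state, the free wave and an error that tends to zero in the energy norm. For the remaining potentials we obtain the same resolution along a set of times of density one, with a steady state that may depend on time.
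\end{abstract}

\title[Soliton resolution in dimension two]{Soliton resolution for the defocusing wave equation with potential in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper describes the long time behavior of large, real-valued solutions of
\begin{equation}\label{NLW}
u_{tt}-\Delta u+Vu+|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R^2 .
\end{equation}
Throughout we fix $p>5$ and $\beta>3$, and we assume that $V$ belongs to the Banach space $\cV$ of real functions with $\la x\ra^{\beta}V\in L^\infty$. We write
$$
f(u)=|u|^{p-1}u,\qquad F(u)=\frac{|u|^{p+1}}{p+1},\qquad e=\tfrac12|\nabla_{t,x}u|^2+F(u),\qquad e_V=e+\tfrac12Vu^2 .
$$
The energy space is $\cH=(\dot H^1\cap L^{p+1})\times L^2$. Since $\dot H^1\cap L^{p+1}\subset L^s$ for $p+1\le s<\infty$, the nonlinearity is locally Lipschitz with values in $L^2$. It follows in the usual way that data in $\cH$ give a unique global solution, that the energy $E=\int e_V\,dx$ is conserved, and that $\vec u=(u,u_t)$ stays bounded in $\cH$.

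The linear equation is well understood. Green \cite{G} considered $H=-\Delta+V$ with $\beta>3$ and zero a regular point of the spectrum. He showed that on the continuous spectrum waves decay at the free rate $t^{-1/2}$, and at the integrable rate $t^{-1}(\log t)^{-2}$ in weighted spaces. This followed work on the Schr\"odinger equation in \cite{Sc,EG}, and Beceanu \cite{Be} later treated almost critical potentials. A main motivation for such estimates is the study of nonlinear problems. They apply near a given equilibrium, once the negative eigenvalues have been projected away. In the plane such an eigenvalue is present whenever $V\not\equiv0$ and $\int V\le0$.

In \eqref{NLW} the exponential growth caused by these eigenvalues saturates, and nonzero \emph{steady states} appear. These are the solutions $\phi\in\dot H^1\cap L^{p+1}$ of
$$
-\Delta\phi+V\phi+f(\phi)=0 .
$$
A deep well has many of them. The soliton resolution conjecture predicts that every solution splits into a steady state and free radiation. See \cite{CKK} for the closely related conjecture of global attraction to stationary states.

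For the quintic equation with potential in three dimensions, Jia, Liu and Xu \cite{JLX} proved this for radial solutions, using the channels of energy of Duyckaerts, Kenig and Merle \cite{DKM}. Jia, Liu, Schlag and Xu \cite{JLSX} described the nonradial solutions that scatter to a given steady state, and posed the problem of describing the others. For the focusing critical equation without symmetry, see \cite{DJKM} for resolution along a sequence of times and \cite{CHS} for a counterexample to resolution with fixed profiles. In the plane, resolution is known for equivariant wave maps \cite{JL}. Decay and scattering for \eqref{NLW} with $V=0$ and weighted data are proved in \cite{WY}. We know of no earlier large data result for \eqref{NLW} in the presence of nonzero steady states, even in the radial case.

\begin{defin}\label{def:nondeg}
A steady state $\phi$ is nondegenerate if, with $\cL_\phi=-\Delta+V+f'(\phi)$, the equation $\cL_\phi W=0$ has no nonzero solution such that $\int|\nabla W|^2+f'(\phi)W^2\,dx<\infty$.
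\end{defin}

For $\phi=0$ this is the condition that zero be a regular point of the spectrum of $H$. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that all steady states are nondegenerate, and let $u$ be a finite energy solution of \eqref{NLW}. Then there are a steady state $\phi$ and a finite energy solution $u_L$ of the free wave equation such that, as $t\to\infty$, for all $0<c<1$ and $A>0$,
\begin{align}
&\|u(t)-\phi\|_{L^{p+1}(\R^2)}+\|\nabla_{t,x}(u-\phi)(t)\|_{L^2(|x|<ct)}\to0,\label{inside}\\
&\|\nabla_{t,x}(u-u_L)(t)\|_{L^2(|x|>t-A)}\to0 .\label{outside}
\end{align}
If in addition
\begin{equation}\label{weight}
\int_{\R^2}\la x\ra^\kappa e(0,x)\,dx<\infty\quad\text{for some }\kappa>1,
\end{equation}
then
\begin{equation}\label{full}
\|\nabla_{t,x}(u-\phi-u_L)(t)\|_{L^2(\R^2)}\to0 .
\end{equation}
\end{theorem}

The spectral hypothesis is generic.

\begin{theorem}\label{thm:generic}
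The potentials for which all steady states are nondegenerate form an open and dense subset of $\cV$.
\end{theorem}

Degenerate states do occur, for instance when a radial potential has a nonradial steady state. Without any spectral hypothesis we prove the following.

\begin{theorem}\label{thm:all}
Let $V\in\cV$ be arbitrary and let $u$ be a finite energy solution. Then \eqref{outside} holds for some finite energy free wave $u_L$. There are also a set $\mathcal T\subset(0,\infty)$ with $|\mathcal T\cap(0,T)|/T\to1$, and steady states $\phi_t$, such that \eqref{inside} holds with $\phi=\phi_t$ as $t\to\infty$ in $\mathcal T$. Under \eqref{weight} the same is true of \eqref{full}.
\end{theorem}

In \eqref{inside} and \eqref{full} the steady state $\phi_t$ is not differentiated in time. We do not remove the exceptional times for degenerate potentials, and we do not prove \eqref{full} without \eqref{weight}.

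The number that governs the problem is
$$
\ell=\frac2{p-1}.
$$
Steady states can have the slow tails $\pm\ell^\ell|x|^{-\ell}$, see \cite{CMV}. The hypothesis $p>5$ says that $\ell<\frac12$, so that radiation decays faster than these tails. Two difficulties result. First, finite energy is much weaker than the scale invariant bound $\int_{|x|>R}e\les R^{-2\ell}$, so perturbation theory is not available at large distances. Second, $f'(\phi)\approx p\ell^2|x|^{-2}$ is a scaling critical potential. In addition, the basic channel of energy inequality fails in even dimensions \cite{CKS}.

We first prove the scale invariant bound, uniformly for large times, with a multiplier whose weight decays into the past. The multiplier is related to those of \cite{DR,Sh1}. This bound makes the limit set of $u$ compact.

Next we show that every invariant probability measure on the limit set is carried by steady states. A monotonicity formula of the type used in \cite{GK} shows that a typical solution has an exact tail at spatial infinity. We then improve the decay of its time derivative one power at a time, and conclude by unique continuation from infinity. For the last step we use weights on the exterior of a light cone, as Alexakis and Shao did in \cite{AS}. The idea of deriving infinite order decay from recurrence in time appears, for periodic spacetimes, in \cite{ASc}.

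Finally, a solution cannot leave a nondegenerate steady state without radiating. Here we use the exponential convergence of threshold solutions, as in \cite{DM}. A channel of energy plays the corresponding role in \cite{JLSX}.

We write $\Box=\partial_t^2-\Delta$, use polar coordinates $(r,\theta)$, and put $\partial_\pm=\partial_t\pm\partial_r$. Implicit constants may depend on $p$, $V$ and the solution $u$. Since $\Box u\in C(\R;L^2)$, the multiplier identities below extend from smooth functions to finite energy solutions by approximation.

Section~\ref{sec:free} contains the estimates for the free operator. In Section~\ref{sec:far} we bound the energy at large radii, and in Section~\ref{sec:limit} we study the limit set. Section~\ref{sec:avg} treats invariant measures. Section~\ref{sec:nondeg} deals with nondegenerate steady states and proves Theorem~\ref{thm:generic}. In Section~\ref{sec:rad} we construct the radiation and finish the proofs of Theorems~\ref{thm:main} and \ref{thm:all}.

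\section{The Free Equation Outside a Cone}\label{sec:free}

For $t_1\in\R$ let
$$
D(t_1)=\{r>|t-t_1|\},\qquad \rho=\big(r^2-(t-t_1)^2\big)^{1/2},\qquad S=(t-t_1)\partial_t+r\partial_r .
$$
For $a>0$ we define
$$
\|w\|_{a,t_1}^2=\iint_{D(t_1)}|w|^2\rho^{2a-2}\,dx\,dt,
$$
and we omit $t_1$ when it is fixed. Note that $\rho\le r$ and
\begin{equation}\label{tint}
\int_{|t-t_1|<r}\rho^{2a-2}\,dt=C_a\,r^{2a-1}.
\end{equation}

Let $q_0\ge0$. Put $t-t_1=e^s\sinh y$, $r=e^s\cosh y$ and $\psi=r^{1/2}w$, and let $K=L^2(\R_y\times S^1)$. Then $\rho=e^s$, and
$$
\|w\|_a=\|e^{as}\psi\|_{L^2(\R_s;K)},\qquad \psi_s=r^{1/2}(S+\tfrac12)w .
$$
A direct computation gives
\begin{equation}\label{ode}
\psi_{ss}+B\psi=h:=-r^{1/2}\rho^2(\Box+q_0r^{-2})w,\qquad B=-\partial_y^2+\sech^2y\,(\partial_\theta^2+\tfrac14-q_0).
\end{equation}
On the Fourier mode $e^{il\theta}$, the operator $B$ is the P\"oschl--Teller operator $-\partial_y^2-\lambda(\lambda+1)\sech^2y$ with $\lambda=\sqrt{l^2+q_0}-\frac12$. Its spectrum consists of $[0,\infty)$ and the eigenvalues $-(\lambda-j)^2$ for integers $0\le j<\lambda$, see \cite[\S23]{LL}. We regard $B$ as the self-adjoint direct sum of these operators.

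Let $\cN(q_0)$ be the closure of
$$
\{0\}\cup\big\{\sqrt{l^2+q_0}-\tfrac12-j:\ l,j=0,1,2,\dots\big\}.
$$
This set is countable, because $\sqrt{l^2+q_0}-l\to0$. Also $\cN(0)=\{0\}\cup(\mathbb Z+\frac12)$.

\begin{lemma}\label{lem:carl}
If $a>0$, $a\notin\cN(q_0)$ and $\|w\|_a<\infty$, then
$$
a\|w\|_a+\|(S+\tfrac12)w\|_a\le\frac{2}{\dist(a,\cN(q_0))}\,\|\rho^2(\Box+q_0r^{-2})w\|_a .
$$
\end{lemma}

\begin{proof}
We may assume that the right side is finite. Let $\widehat\psi(\zeta)=\int e^{\zeta s}\psi\,ds$ for $\operatorname{Re}\zeta=a$. On each Fourier mode in $\theta$, \eqref{ode} gives $(\zeta^2+B)\widehat\psi(\zeta)=\widehat h(\zeta)$ for almost every such $\zeta$.

For real $k$ we have $|\zeta^2+k^2|=|\zeta+ik||\zeta-ik|\ge a|\zeta|$. For positive $k\in\cN(q_0)$ we have $|\zeta^2-k^2|\ge|a-k||\zeta|$. The spectral theorem therefore gives
$$
|\zeta|\,\|\widehat\psi(\zeta)\|_K\le\dist(a,\cN(q_0))^{-1}\|\widehat h(\zeta)\|_K .
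$$
Since $|\zeta|\ge a$, the lemma follows from Plancherel's theorem.
\end{proof}

\begin{corollary}\label{cor:ucp}
If $|\Box w|\le Cr^{-2}|w|$ in $D(t_1)$ and $\|w\|_a<\infty$ for all large $a$, then $w=0$ in $D(t_1)$.
\end{corollary}

\begin{proof}
Take $q_0=0$ and a large integer $a$. Then $a\|w\|_a\le4C\|w\|_a$.
\end{proof}

The next lemma transfers decay from the past half of $D(t_1)$ to the future half.

\begin{lemma}\label{lem:half}
Let $0<a<a'<a+1$ with $a,a'\notin\mathbb Z+\frac12$. If
$$
\|w\|_a+\|\rho^2\Box w\|_a+\|\rho^2\Box w\|_{a'}+\|\mathbf 1_{\{t<t_1\}}w\|_{a'}<\infty,
$$
then $\|w\|_{a'}<\infty$.
\end{lemma}

\begin{proof}
Take $q_0=0$. The function $\widehat h$ is holomorphic in $a<\operatorname{Re}\zeta<a'$, with uniformly bounded $L^2$ norms on vertical lines. In this strip $(\zeta^2+B)^{-1}$ has at most one pole. The pole is simple and lies at a half-integer $k$, and away from it the resolvent is $O(|\zeta|^{-1})$.

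Moving the line of integration in the inversion formula from $a$ to $a'$, we obtain
$$
\psi=e^{-ks}\varphi+\widetilde\psi,\qquad \varphi\in\ker(B+k^2),\qquad e^{a's}\widetilde\psi\in L^2(\R;K),
$$
with $\varphi=0$ if there is no pole. The set $t<t_1$ is the set $y<0$. There $e^{a's}\psi$ is square integrable as well, so $\varphi=0$ for $y<0$. Each Fourier coefficient of $\varphi$ solves a linear ordinary differential equation in $y$. Hence $\varphi=0$.
\end{proof}

\section{Large Radii}\label{sec:far}

From now on $u$ is a fixed finite energy solution. This section proves the scale invariant bound on its energy.

\begin{prop}\label{prop:far}
There is a number $E_\infty$ such that, for all $0<c<1$ and $R\ge1$,
\begin{align}
&\lim_{t\to\infty}\int_{r<ct}e_V\,dx=E_\infty,\label{Einf}\\
&\limsup_{t\to\infty}\Big(\int_{R<r<ct}e\,dx+\int_{r>R}F(u)\,dx\Big)\le C_c\,R^{-2\ell}.\label{tail}
\end{align}
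\end{prop}

By the energy bound and H\"older's inequality, uniformly in $t$,
\begin{equation}\label{apriori}
\int\frac{|u|}{\la x\ra}\Big(|\nabla_{t,x}u|+\frac{|u|}r\Big)dx\les1,\qquad \int_{r>R}|V|u^2\,dx\les R^{2-\beta}.
\end{equation}
For a bounded Lipschitz weight $\chi(t,r)$ we have the energy identity
\begin{equation}\label{energy}
\frac d{dt}\int\chi e_V\,dx=\int(\chi_te_V-\chi_ru_tu_r)\,dx .
\end{equation}
We set
$$
g=(\partial_+u)^2+r^{-2}u_\theta^2+F(u),\qquad \mu=\min\big(r^{-2}u^2,\ r^{-2-2\ell}\big).
$$
Thus $\frac12g\le e+u_tu_r\le g$. By Young's inequality, for every $\eps>0$,
\begin{equation}\label{young}
r^{-2}u^2\le\eps F(u)+C_\eps\,\mu .
\end{equation}

\begin{lemma}\label{lem:mult}
Let $1<\gamma<2$. Let $\alpha(t,r)\ge0$ be bounded and Lipschitz on $[t_1,t_2]\times[0,\infty)$, with $\alpha=O(r^\gamma)$ and
$$
\partial_-\alpha\le0,\qquad 0\le r\,\partial_+\alpha\le\gamma\alpha .
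$$
Then, with a constant that does not depend on $\alpha$, $t_1$ or $t_2$,
\begin{multline*}
\int\alpha g\,dx\Big|_{t=t_2}+\int_{t_1}^{t_2}\!\!\int\min\Big(|\partial_-\alpha|,\frac\alpha r\Big)g\,dx\,dt\\
\les\int\alpha(g+\mu)\,dx\Big|_{t=t_1}+\int\alpha\mu\,dx\Big|_{t=t_2}+\int_{t_1}^{t_2}\Big(\int\frac{\alpha\mu}r\,dx+\sup_x\alpha\la x\ra^{1-\beta}\Big)dt .
\end{multline*}
\end{lemma}

\begin{proof}
The function $\psi=r^{1/2}u$ solves
$$
\partial_-\partial_+\psi-r^{-2}(\psi_{\theta\theta}+\tfrac14\psi)+r^{-(p-1)/2}f(\psi)+V\psi=0 .
$$
Multiply by $\alpha\partial_+\psi$ and integrate in $dr\,d\theta$. With $Z=\partial_+u+\frac u{2r}$, the result is
\begin{multline*}
\frac d{dt}\int\alpha\Big(\frac{Z^2}2+\frac{u_\theta^2}{2r^2}+F(u)-\frac{u^2}{8r^2}\Big)dx
=\int\Big[\frac{\partial_-\alpha}2Z^2+\Big(\partial_+\alpha-\frac{2\alpha}r\Big)\Big(\frac{u_\theta^2}{2r^2}-\frac{u^2}{8r^2}\Big)\\
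+\Big(\partial_+\alpha-\frac{(p-1)\alpha}{2r}\Big)F(u)-\alpha VuZ\Big]dx .
\end{multline*}
There is no contribution from the origin. Indeed, a cutoff at $r\approx\sigma$ produces an error $\sigma^{\gamma-1}\int_{r\les\sigma}(e+\sigma^{-2}u^2)\,dx$. This tends to zero with $\sigma$, because $\gamma>1$ and $u\in L^s$ for all large $s$.

Since $\frac{p-1}2>2$, the integrand on the right is at most
$$
-\frac{|\partial_-\alpha|}2Z^2-(2-\gamma)\frac\alpha r\Big(\frac{u_\theta^2}{2r^2}+F(u)\Big)+\frac{\alpha u^2}{4r^3}+\alpha|VuZ| .
$$
Integrate in time. We use $(\partial_+u)^2\le2Z^2+r^{-2}u^2$, absorb the terms containing $u^2$ by \eqref{young}, and bound the last term by \eqref{apriori}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:far}]
As $\ell<\frac12$, we may fix $\gamma\in(1+2\ell,2)$. If $\Lambda\ge1$ and $\alpha\le\min(1,2r/\Lambda)^\gamma$, then
\begin{equation}\label{errors}
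\int\alpha\mu\,dx\les\Lambda^{-2\ell},\qquad \int\frac{\alpha\mu}r\,dx+\sup_x\alpha\la x\ra^{1-\beta}\les\Lambda^{-1-2\ell}.
\end{equation}

Fix $t_0\ge1$. On $0\le t\le t_0$ we take
$$
\alpha=\min\Big(1,\frac{2r}{r+\Lambda}\Big)^\gamma,\qquad \Lambda=R+t_0-t .
$$
Where $\alpha<1$ we have $r<\Lambda$. There $r\partial_+\alpha=\gamma\alpha$ and $\partial_-\alpha=\gamma\alpha\big(\frac2{r+\Lambda}-\frac1r\big)\le0$. Lemma~\ref{lem:mult} and \eqref{errors} give
\begin{equation}\label{past}
\int\min(1,r/R)^\gamma g(t_0)\,dx\les R^{-2\ell}+\delta(t_0),\qquad \delta(t_0):=\int\min(1,2r/t_0)^\gamma g(0)\,dx .
\end{equation}
By dominated convergence, $\delta(t_0)\to0$ as $t_0\to\infty$. This proves the bound for $F(u)$ in \eqref{tail}.

On $t\ge t_0$ we take instead $\alpha=\min(1,r/\Lambda)^\gamma$ with $\Lambda=R+t-t_0$. For $r<\Lambda$ we have $\partial_\pm\alpha=\gamma\alpha(\pm\frac1r-\frac1\Lambda)$, so the lemma applies again. Fix $c'\in(c,1)$. Using \eqref{errors} and \eqref{past}, we obtain
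\begin{equation}\label{future}
\int_{t_0}^\infty\frac1\Lambda\int_{c'\Lambda<r<\Lambda}g\,dx\,dt\les R^{-2\ell}+\delta(t_0).
\end{equation}

Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,c']$ and $\chi=0$ on $[1,\infty)$. By \eqref{energy},
$$
\frac d{dt}\int\chi\Big(\frac r\Lambda\Big)e_V\,dx=\frac1\Lambda\int\Big|\chi'\Big(\frac r\Lambda\Big)\Big|\Big(\frac r\Lambda e_V+u_tu_r\Big)dx\le\frac C\Lambda\int_{c'\Lambda<r<\Lambda}(g+|V|u^2)\,dx .
$$
Integrate from $t_0$, using \eqref{future} and \eqref{apriori}. For large $t$ we have $ct<c'\Lambda$. Letting $t\to\infty$ and then $t_0\to\infty$, we find
$$
\limsup_{t\to\infty}\int_{r<ct}e_V\,dx\le\liminf_{t\to\infty}\int_{r<R}e_V\,dx+C_cR^{-2\ell}.
$$
On the other hand, $\int_{r<R}e_V\le\int_{r<ct}e_V+CR^{2-\beta}$ when $ct>R$. Letting $R\to\infty$ in these two inequalities shows that the limit \eqref{Einf} exists and does not depend on $c$. The first inequality and \eqref{apriori} then give the rest of \eqref{tail}.
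\end{proof}

\section{Limiting Solutions}\label{sec:limit}

By the \emph{local topology} we mean that of $H^1_{\loc}\times L^2_{\loc}$. By finite speed of propagation, the flow of \eqref{NLW} is continuous in this topology on bounded subsets of $\cH$. Let $\Omega$ be the set of local limits of $\vec u(t_n)$ with $t_n\to\infty$. We call a solution $U$ with data in $\Omega$ a \emph{limiting solution}.

\begin{prop}\label{prop:limit}
The orbit $\{\vec u(t):t\ge0\}$ is precompact in the local topology. The set $\Omega$ is compact in $\cH$ and invariant in both time directions, and $E=E_\infty$ on $\Omega$. Every limiting solution satisfies, for all $t\in\R$ and $R\ge1$,
\begin{align}
\int_{r>R}\big(|\nabla_{t,x}U|^2+|U|^{p+1}\big)\,dx&\les R^{-2\ell},\label{Utail}\\
|U(t,x)|&\les\la x\ra^{-\ell}.\label{Upt}
\end{align}
The functions $U^R(t,x)=R^\ell U(Rt,Rx)$, $R\ge1$, form a precompact set in $C_{\loc}(\R\times(\R^2\setminus\{0\}))$.
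\end{prop}

We begin with the assertions at the level of the energy.

\begin{lemma}\label{lem:cpt}
Every sequence $t_n\to\infty$ has a subsequence along which $u_n=u(t_n+\cdot)$ converges in $C_{\loc}(\R;L^{p+1}(\R^2))$ to a solution $U$ satisfying \eqref{Utail}. Moreover, $\vec u_n(t)\to\vec U(t)$ in the local topology for every $t$.
\end{lemma}

\begin{proof}
By the theorems of Rellich and Arzel\`a--Ascoli, a subsequence converges to some $U$ in $C_{\loc}(\R;L^s_{\loc})$ for all $s<\infty$. By \eqref{tail} it also converges in $C_{\loc}(\R;L^{p+1})$, and $U$ satisfies \eqref{Utail}. The limit solves \eqref{NLW} and $\Box U\in L^\infty_tL^2_x$, so it is a finite energy solution.

It remains to prove the convergence of the derivatives, say at $t=0$ on a ball $B_R$. Let $d_n=u_n-U$ and $T>4R$. Since $\Box d_n\to0$ in $L^1_{\loc}(\R;L^2_{\loc})$, we may replace $d_n$ by the free wave with the same data at time $-T$. Only the data in $r<2T$ matter. Split them smoothly into a part supported in $r<T/2$ and a part supported in $r>T/4$.

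The first part tends weakly to zero, and its evolution on $\{0\}\times B_R$ is given by a smooth kernel. Its contribution therefore tends to zero. By \eqref{tail} and \eqref{Utail}, the second part has energy $O(T^{-2\ell})+o(1)$ in $r<2T$. Hence
$$
\limsup_{n\to\infty}\|\nabla_{t,x}d_n(0)\|^2_{L^2(B_R)}\les T^{-2\ell},
$$
and $T$ is arbitrary.
\end{proof}

It follows that the orbit is precompact, and that $\Omega$ is invariant and compact in the local topology. By \eqref{Utail}, $\Omega$ is compact in $\cH$. By Proposition~\ref{prop:far}, $E=E_\infty$ on $\Omega$.

The pointwise bound comes from the dispersive rate $t^{-1/2}$. Let $P_N$, $N\in2^{\mathbb Z}$, be the Littlewood--Paley projections in $x$.

\begin{lemma}\label{lem:LP}
Every limiting solution satisfies $|P_NU(t,x)|\les N^\ell(1+N\la x\ra)^{-1/2}$.
\end{lemma}

\begin{proof}
For dyadic $M\ge1$ let $A_M=\{M\le\la y\ra<2M\}$. By \eqref{Utail}, scaling and the Sobolev inequality,
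$$
\|U(t)\|_{L^k(A_M)}\les M^{2/k-\ell}\quad(1\le k<\infty),\qquad \|\nabla_{t,x}U(t)\|_{L^2(A_M)}\les M^{-\ell}.
$$
Let $I$ be an interval of length at most $4M$ and let $t_0\in I$. We have
$$
\sup_I|U|^k\le|U(t_0)|^k+k\int_I|U|^{k-1}|U_t|\,dt .
$$
So for $k\ge2$ the same $L^k$ bound holds for $\sup_{t\in I}|U|$. Consequently $G=\Box U=-VU-f(U)$ satisfies
\begin{equation}\label{Gmax}
\Big\|\sup_{t\in I}|G|\Big\|_{L^2(A_M)}\les M^{-1-\ell}.
\end{equation}

Let $\chi\in C_c^\infty(\R^2)$ equal one near the origin. Put $\chi_N(y)=\chi(Ny)$ if $N<1$, and $\chi_N=0$ if $N\ge1$. Since $\|\chi_NU\|_1\les N^{\ell-2}$, the function $P_N(\chi_NU)$ obeys the required bound.

The remainder $\widetilde U=(1-\chi_N)U$ has a precompact orbit in $\dot H^1\times L^2$, and free waves tend weakly to zero. We may therefore let the initial time tend to $-\infty$ in Duhamel's formula:
$$
P_N\widetilde U(t,x)=\int_0^\infty\!\!\int K_N(\tau,x-y)\,\Box\widetilde U(t-\tau,y)\,dy\,d\tau .
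$$
Here $K_N(\tau,\cdot)$ is the kernel of $P_N\sin(\tau|D|)/|D|$. The asymptotics of the Bessel function $J_0$ give the standard bound
$$
|K_N(\tau,z)|\les N\la Nz\ra^{-1/2}\la N(\tau-|z|)\ra^{-2}.
$$

The commutator $\Box\widetilde U-(1-\chi_N)G$ is supported in $|y|\approx1/N$ and is $O(N^\ell)$ in $L^1_y$. It contributes $O(N^\ell\la Nx\ra^{-1/2})$, and it is absent when $N\ge1$.

For the part of $(1-\chi_N)G$ in $A_M$, substitute $\tau=|x-y|+\sigma$. For fixed $\sigma$ the time $t-\tau$ ranges over an interval of length at most $4M$. By \eqref{Gmax} this part contributes at most a constant times
$$
\big\|\,|N(x-\cdot)|^{-1/2}\big\|_{L^2(A_M)}M^{-1-\ell}\les M^{-\ell}\big(N\max(M,\la x\ra)\big)^{-1/2}.
$$
Only $M\gtrsim\max(1,1/N)$ occur. Summing over these $M$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Since $0<\ell<\frac12$, summing Lemma~\ref{lem:LP} over $N$ gives \eqref{Upt}. After rescaling, the lemma gives
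$$
|P_NU^R|\les N^\ell(1+N|x|)^{-1/2}.
$$
So $\sum_NP_NU^R$ converges uniformly in $R$ and locally uniformly in $x\ne0$. For fixed $N$, the functions $\nabla_{t,x}P_NU^R$ are bounded uniformly in $R$, because \eqref{Utail} bounds $\nabla_{t,x}U^R$ in $L^1$ on every unit ball. The last assertion now follows from the Arzel\`a--Ascoli theorem.
\end{proof}

We record one consequence of \eqref{Upt}. The difference $w=U_1-U_2$ of two limiting solutions solves
\begin{equation}\label{diff}
\Box w+qw=0,\qquad q=V+\int_0^1f'\big(\sigma U_1+(1-\sigma)U_2\big)\,d\sigma,\qquad |q|\les\la x\ra^{-2}.
\end{equation}

\section{Time Averages}\label{sec:avg}

The potential $q$ in \eqref{diff} is critical, time dependent and possibly large. We control it along typical orbits.

\begin{prop}\label{prop:avg}
If $\mathbb P$ is an invariant Borel probability measure on $\Omega$, then $\mathbb P$-almost every limiting solution is a steady state.
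\end{prop}

Since the sets $\cN(q_0)$ are countable, we can fix numbers $a_j\notin\cN(0)\cup\cN(p\ell^2)$, $j\ge1$, such that
$$
\tfrac12<a_1<\tfrac12+\ell,\qquad \max(1,a_j)<a_{j+1}<a_j+1,\qquad a_j\to\infty .
$$
The density of a set $\cG\subset\R$ means $\lim_{T\to\infty}|\cG\cap[-T,T]|/2T$.

\begin{lemma}\label{lem:typ}
For $\mathbb P$-almost every $U$ the following hold.
\begin{enumerate}
\item The function $t_1\mapsto\|U_t\|_{a_1,t_1}$ is locally integrable.
\item There is $b\in\{0,\pm\ell^\ell\}$ such that, for every $\eps>0$ and all large $R_0$, the set
$$
\cG=\big\{t_1:\ |r^\ell U-b|\le\eps\ \text{ on }D(t_1)\cap\{r\ge R_0\}\big\}
$$
has density at least $0.999$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance, \eqref{tint} and \eqref{Utail},
$$
\mathbb E\|U_t\|_{a_1,t_1}^2=C\,\mathbb E\int r^{2a_1-1}|U_t(0,x)|^2\,dx<\infty,
$$
because $0<2a_1-1<2\ell$. Fubini's theorem gives (1).

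For (2), let $v=r^\ell U$ and $s=\log r$. Then
$$
v_{ss}-2\ell v_s+\ell^2v+v_{\theta\theta}-f(v)-r^2v_{tt}-r^2Vv=0 .
$$
Multiplying by $v_s$, we obtain
$$
\partial_sJ-\partial_t(r^2v_tv_s)+\partial_\theta(v_\theta v_s)=2\ell v_s^2+r^2v_t^2+r^2Vvv_s,
$$
where $J=\frac12(v_s^2+\ell^2v^2-v_\theta^2+r^2v_t^2)-F(v)$. By \eqref{Utail}, each term of $J$ has a uniformly bounded integral over the sets $[s_0,s_0+1]\times S^1$, $s_0\ge0$.

Integrate the identity over $0\le t\le1$ against a cutoff in $s$ that equals one on $[1,n]$ and is supported in $[0,n+1]$, and take expectations. The time derivative drops out by invariance. The terms containing $J$ and $V$ are bounded uniformly in $n$. Thus $\mathbb E\int_1^\infty\!\int(v_s^2+r^2v_t^2)\,d\theta\,ds<\infty$. By invariance again, almost surely
$$
\int_1^\infty\frac1r\int_{|t|<2r}\int_{S^1}(v_s^2+r^2v_t^2)\,d\theta\,dt\,ds<\infty .
$$

The integrand and the measure here are scale invariant. Hence, in $\{|t|<2r\}$, every limit of $U^R$ as $R\to\infty$ has the form $r^{-\ell}\Theta(\theta)$. It solves \eqref{NLW} with $V=0$, so $\Theta''+\ell^2\Theta=f(\Theta)$. With $\overline\Theta$ the mean of $\Theta$, we get
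$$
\int(\Theta')^2+\int\big(f(\Theta)-f(\overline\Theta)\big)(\Theta-\overline\Theta)=\ell^2\int(\Theta-\overline\Theta)^2\le\ell^2\int(\Theta')^2 .
$$
So $\Theta$ is one of the constants $0,\pm\ell^\ell$.

By Proposition~\ref{prop:limit} and continuity in $R$, there is a single constant $b=b(U)$ such that $r^\ell U\to b$ as $r\to\infty$, uniformly for $|t|\le\frac32r$. In particular $b$ is unchanged by time translation. For fixed $\eps$, the events $\{0\in\cG\}$ increase with $R_0$ to an event of full probability. By Birkhoff's theorem, the density of $\cG$ is almost surely the conditional probability of $\{0\in\cG\}$ given the invariant sets. This increases almost surely to one. Taking $\eps$ rational proves (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:avg}]
Fix $U$ as in Lemma~\ref{lem:typ}. Put $q_0=f'(b)\in\{0,p\ell^2\}$ and $w_h=U(\cdot+h)-U$. We prove by induction on $j$ that
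\begin{equation}\label{ind}
\|w_h\|_{a_j,t_1}<\infty\quad\text{for all }h>0\text{ and }t_1\in\R .
\end{equation}
Since $\|w_h\|_{a,t_1}\le\int_0^h\|U_t\|_{a,t_1+\tau}\,d\tau$, the case $j=1$ follows from Lemma~\ref{lem:typ}(1).

Assume \eqref{ind} for $a=a_j$. The function $w_h$ solves \eqref{diff}. Given $\eta>0$, choose $\eps$ small and $R_0$ large in Lemma~\ref{lem:typ}(2). If both $t_1$ and $t_1+h$ lie in $\cG$, then $|r^2q-q_0|\le\eta$ on $D(t_1)\cap\{r\ge R_0\}$. Hence on $D(t_1)$
$$
|\rho^2(\Box+q_0r^{-2})w_h|\le\eta|w_h|+C\,\mathbf 1_{\{r<R_0\}} .
$$
We take $\eta$ small, depending on $a$. By \eqref{ind}, the first term can be absorbed in Lemma~\ref{lem:carl}. Writing $S_{t_1}$ for the vector field $S$ with vertex $t_1$, we obtain
\begin{equation}\label{unif}
\|w_h\|_{a,t_1}+\|S_{t_1}w_h\|_{a,t_1}\le C\qquad\text{whenever }t_1,\ t_1+h\in\cG .
\end{equation}
The constant does not depend on $t_1$ or $h$.

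Let $R$ be so large that $|[-5R,5R]\setminus\cG|\le R/50$. Let $|\tau|\le3R$ and $0<h\le R$, and put
$$
Q=\{R<r<2R,\ |t-\tau|<R/4\}.
$$
We can find $t_1\in[\tau-\frac R4,\tau-\frac R8]$ and $t_2\in[\tau+\frac R8,\tau+\frac R4]$ with $t_i,\ t_i+h\in\cG$. For both vertices $\rho\approx R$ on $Q$. Since $S_{t_1}-S_{t_2}=(t_2-t_1)\partial_t$, \eqref{unif} gives
$$
\|w_h\|_{L^2(Q)}+R\|\partial_tw_h\|_{L^2(Q)}\les R^{1-a}\qquad\text{for all }0<h\le R .
$$
We now use the identity
$$
U_t=\frac1Rw_R-\frac1R\int_0^R\partial_tw_h\,dh .
$$
It gives $\|U_t\|_{L^2(Q)}\les R^{-a}$, a gain of one power of $R$. Thus, for all large $R$,
$$
\int_{|t|<3R}\int_{R<r<2R}|U_t|^2\,dx\,dt\les R^{-2a}.
$$
As $1<a_{j+1}<a+1$, we have $\rho^{2a_{j+1}-2}\le r^{2a_{j+1}-2}$. Summing over dyadic $R$ shows that $\|U_t\|_{a_{j+1},t_1}$ is locally bounded in $t_1$. This proves \eqref{ind} for $j+1$.

By H\"older's inequality, $\|w_h\|_{a,t_1}<\infty$ for every $a\ge a_1$. By \eqref{diff} and Corollary~\ref{cor:ucp}, $w_h=0$ on every $D(t_1)$. So $U$ does not depend on time.
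\end{proof}

\begin{corollary}\label{cor:dens}
The set $\Omega$ contains a point $(\phi,0)$ with $\phi$ a steady state. There are a set $\mathcal T$ of density one in $(0,\infty)$ and steady states $\phi_t$, with $(\phi_t,0)\in\Omega$, such that \eqref{inside} holds with $\phi=\phi_t$ as $t\to\infty$ in $\mathcal T$.
\end{corollary}

\begin{proof}
Let $\Omega_0$ be the set of stationary points of $\Omega$. The measures $\frac1T\int_0^T\delta_{\vec u(t)}\,dt$ live on the closure of the orbit, which is a compact metric space in the local topology. Each of their weak limits as $T\to\infty$ is an invariant probability measure on $\Omega$. By Proposition~\ref{prop:avg} it is carried by $\Omega_0$. Hence $\Omega_0\ne\emptyset$ and
$$
\frac1T\int_0^T\dist(\vec u(t),\Omega_0)\,dt\to0 .
$$
So the distance tends to zero along a set of density one. The bounds \eqref{tail} and \eqref{Utail} upgrade this local convergence to \eqref{inside}.
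\end{proof}

\section{Nondegenerate Steady States}\label{sec:nondeg}

\subsection{Convergence for all times}

It is enough that a single limit point be nondegenerate.

\begin{prop}\label{prop:nondeg}
If $(\phi,0)\in\Omega$ and $\phi$ is a nondegenerate steady state, then $\Omega=\{(\phi,0)\}$. In particular, \eqref{inside} holds.
\end{prop}

Let $m=\la x\ra^{-\beta}$, and let $X$ be the space with norm $\|W\|_X^2=\int|\nabla W|^2+mW^2\,dx$. By the Poincar\'e inequality on dyadic balls, $X$ contains every function with $\nabla W\in L^2$, and $X$ embeds compactly in $L^2(m\,dx)$.

For locally integrable $q\ge0$ let $X_q=\{W\in X:\int qW^2<\infty\}$, with its natural norm. The set $C_c^\infty$ is dense in $X_q$. To see this, truncate $W$, multiply by logarithmic cutoffs whose gradients tend to zero in $L^2$, and mollify.

The operator $\cL_\phi$ on $L^2$ has finitely many negative eigenvalues $-k_j^2$. The corresponding orthonormal eigenfunctions $Y_j$ are bounded and decay exponentially. We write $z(W)=(\la W,Y_j\ra)_j$.

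\begin{lemma}\label{lem:exp}
Under the hypotheses of Proposition~\ref{prop:nondeg} there are $\eps_0,k>0$ with the following property. If $U$ is a limiting solution and $w=U-\phi$ satisfies $\|w(t)\|_{p+1}\le\eps_0$ for all $t\le0$, then
\begin{equation}\label{expdecay}
\|w(t)\|_{H^1}+\|w_t(t)\|_2\les e^{kt},\qquad t\le0 .
\end{equation}
\end{lemma}

\begin{proof}
We first claim that if $(\phi+w,w')\in\Omega$ and $\|w\|_{p+1}$ is small enough, then
\begin{equation}\label{coerc}
\|w\|_X+\|w'\|_2\les|z(w)| .
\end{equation}
If not, there are points $(\phi+w_n,w_n')\in\Omega$ with $\|w_n\|_{p+1}\to0$ and $|z(w_n)|=o(N_n)$, where $N_n=\|w_n\|_X+\|w_n'\|_2>0$. The energy is constant on $\Omega$, and $\phi$ is a critical point of it. Taylor's formula therefore gives
\begin{equation}\label{level}
\|w_n'\|_2^2+\int|\nabla w_n|^2+(V+q_n)w_n^2\,dx=0,\qquad q_n=2\int_0^1(1-\sigma)f'(\phi+\sigma w_n)\,d\sigma\ge0 .
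\end{equation}
Pass to a subsequence with $w_n/N_n\rightharpoonup W$ in $X$. By compactness and Fatou's lemma, $W\in X_{f'(\phi)}$, $z(W)=0$ and $\la\cL_\phi W,W\ra\le0$.

The quadratic form $\la\cL_\phi\cdot,\cdot\ra+\sum_jk_j^2\la\cdot,Y_j\ra^2$ is nonnegative on $C_c^\infty$, and hence on $X_{f'(\phi)}$. So $W$ lies in its null space, which means that $\cL_\phi W=0$. By nondegeneracy, $W=0$. Then $\int mw_n^2=o(N_n^2)$, and \eqref{level} gives $N_n^2=o(N_n^2)$. This contradiction proves \eqref{coerc}.

If $\cL_\phi$ has no negative eigenvalues, then \eqref{coerc} gives $w=0$. Otherwise let $z(t)=z(w(t))$ and $2k=\min_jk_j$. Since $U$ and $\phi$ are bounded, the equation and \eqref{coerc} give
$$
\ddot z_j=k_j^2z_j+O(\|w\|_X^2)=k_j^2z_j+O(|z|^2).
$$
Also $|z|\les\eps_0$. For small $\eps_0$ it follows that $\frac{d^2}{dt^2}|z|^2\ge4k^2|z|^2$ on $t\le0$. As $z$ is bounded, the maximum principle gives $|z(t)|\le|z(0)|e^{kt}$. Now \eqref{expdecay} follows from \eqref{coerc} and $w(t)=\int_{-\infty}^tw_t$.
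\end{proof}

\begin{lemma}\label{lem:noexp}
If $w$ is the difference of two limiting solutions and satisfies \eqref{expdecay}, then $w(0)=0$.
\end{lemma}

\begin{proof}
We work in $D=D(0)$. For $d\ge2$ and $t\ge-d/2$ put
$$
N(t)=\|\nabla_{t,x}w(t)\|_{L^2(r>t+d)}+(t+d)^{-1}\|w(t)\|_{L^2(r>t+d)} .
$$
By \eqref{diff} and the energy inequality outside a cone,
$$
N(t)\le N(-d/2)+C\int_{-d/2}^t\frac{N(t')}{t'+d}\,dt' .
$$
So Gronwall's inequality and \eqref{expdecay} give $N(t)\les(t+d)^Ce^{-kd/2}$. For $t\le-d/2$ we use \eqref{expdecay} directly. Take $d=r^\ell$ and apply the Sobolev inequality in the radial variable. For every $n$ we obtain
\begin{equation}\label{rapid}
r\int_{S^1}w^2\,d\theta\le C_n\la r\ra^{-n}\qquad\text{on }D\cap\{r-t\ge r^\ell\}.
\end{equation}

On the rest of $D$, and for large $r$, we compare with the circle of radius $r+2r^\ell$, on which \eqref{rapid} applies. By Cauchy--Schwarz and \eqref{Utail},
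$$
r\int_{S^1}w^2\,d\theta\les r^\ell\int_{|x|>r}|\nabla w|^2\,dx+r^{-1}\les r^{-\ell}.
$$
Since $w$ is bounded, \eqref{tint} now shows that $\|w\|_a<\infty$ for $a=\ell/4$.

Suppose that $\|w\|_a<\infty$ for some $a>0$ with $2a\notin\mathbb Z$. By \eqref{diff}, $|\rho^2\Box w|\les(\rho/r)^2|w|$. Where $r-t<r^\ell$ and $r\ge1$ we have $\rho^2\le2r^{1+\ell}$, and so
$$
\rho^{1/2}(\rho/r)^2\les r^{\frac54(1+\ell)-2}\le1 .
$$
Together with \eqref{rapid}, this shows that $\|\rho^2\Box w\|_{a+1/2}<\infty$. By \eqref{rapid} we also have $\|\mathbf 1_{\{t<0\}}w\|_{a+1/2}<\infty$. Lemma~\ref{lem:half} then gives $\|w\|_{a+1/2}<\infty$.

By induction, $\|w\|_a$ is finite for all $a\ge\ell/4$. Corollary~\ref{cor:ucp} shows that $w=0$ in $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nondeg}]
Let $d(t)=\|u(t)-\phi\|_{p+1}$. If $d(t)\to0$, then every limiting solution equals $\phi$, and we are done.

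Otherwise choose $0<\eps<\min(\eps_0,\limsup d)$. Take $s_n\to\infty$ with $\vec u(s_n)\to(\phi,0)$ locally, and let $t_n$ be the first time after $s_n$ at which $d=\eps$. By Lemma~\ref{lem:cpt}, $u(s_n+\cdot)\to\phi$ in $C_{\loc}(\R;L^{p+1})$. So $t_n-s_n\to\infty$.

A limit $U$ of $u(t_n+\cdot)$ then satisfies $\|U(t)-\phi\|_{p+1}\le\eps$ for $t\le0$, with equality at $t=0$. This contradicts Lemmas~\ref{lem:exp} and \ref{lem:noexp}.

Thus $\vec u(t)\to(\phi,0)$ locally, and \eqref{inside} follows from \eqref{tail}.
\end{proof}

\subsection{Generic potentials}

We use a transversality argument, as is done in three dimensions in \cite{JLX}. Because of the slow tails, we first invert the monotone part of the equation.

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $\mathcal K=L^2(m\,dx)$. For $h\in\mathcal K$ let $\cS(h)\in\dot H^1\cap L^{p+1}$ be the solution of
$$
-\Delta\phi+m\phi+f(\phi)=mh,
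$$
obtained by minimizing a strictly convex functional. By the monotonicity of $f$, the map $\cS$ is continuous into $X\cap L^{p+1}$.

For $0\le q\in L^{\frac{p+1}{p-1}}$ let $\cR_qh\in X_q$ solve $(-\Delta+m+q)W=mh$. The operator $\cR_q$ is compact and self-adjoint on $\mathcal K$, and it is bounded into $X$ uniformly in $q$.

Suppose that $q_n\to q$ in $L^{\frac{p+1}{p-1}}$ and $h_n\rightharpoonup h$. Any weak limit in $X$ of $\cR_{q_n}h_n$ lies in $X_q$, by Fatou's lemma, and solves the limiting equation. It therefore equals $\cR_qh$. Since $X\subset\mathcal K$ compactly, $\cR_q$ depends continuously on $q$ in operator norm.

We have $\cS(h')-\cS(h)=\cR_q(h'-h)$, where $q$ is the difference quotient of $f$ between $\cS(h)$ and $\cS(h')$. It follows that $\cS$ is $C^1$ on $\mathcal K$, with $\cS'(h)=\cR_{f'(\cS(h))}$.

The steady states are the zeros of the $C^1$ map
$$
\Phi:\cV\times\mathcal K\to\mathcal K,\qquad \Phi(V,\phi)=\phi-\cS\big((1-V/m)\phi\big).
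$$
At a zero, $\partial_\phi\Phi=I-\cR_{f'(\phi)}(1-V/m)$ is Fredholm of index zero. It is invertible exactly when $\phi$ is nondegenerate. For $V$ in a bounded set, the steady states are bounded in $X$, as one sees by multiplying their equation by $\phi$. They are therefore precompact in $\mathcal K$. This proves openness.

For density, fix $V_0$. By the analytic Fredholm theorem, $\phi=0$ is nondegenerate for $V_0+\eps m$ for all small $\eps\ne0$. So we may assume that it is nondegenerate for $V_0$. It is then an isolated and nondegenerate zero, uniformly for $V$ near $V_0$.

At a zero with $\phi\ne0$, the full derivative of $\Phi$ is onto. Indeed, let $\eta$ be orthogonal to its range, and put $W=\cR_{f'(\phi)}\eta$. Then $\eta=(1-V/m)W$, so $\cL_\phi W=0$. Also $\int\dot V\phi W\,dx=0$ for all $\dot V\in\cV$. Thus $W$ vanishes on the open set where $\phi\ne0$. By elliptic unique continuation $W=0$, and so $\eta=0$.

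By compactness there are $V_1,\dots,V_n\in\cV$ such that $(\sigma,\phi)\mapsto\Phi(V_0+\sum\sigma_iV_i,\phi)$ is a submersion at all its zeros with $\phi\ne0$ and $|\sigma|$ small. These zeros form a $C^1$ manifold of dimension $n$. By Sard's theorem, almost every small $\sigma$ is a regular value of the projection of this manifold to $\R^n$. For such $\sigma$ all steady states are nondegenerate.
\end{proof}

\section{Radiation}\label{sec:rad}

It remains to describe $u$ near the light cone. No spectral hypothesis is needed here. For the analogue of the first assertion below with $V=0$ in dimensions three to five, see \cite{Sh2}.

\begin{prop}\label{prop:rad}
There is a finite energy free wave $u_L$ for which \eqref{outside} holds for all $A$. If \eqref{weight} holds, then also
\begin{equation}\label{middle}
\lim_{A\to\infty}\limsup_{t\to\infty}\int_{t/2<r<t-A}e\,dx=0 .
\end{equation}
\end{prop}

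We use the radiation field of a free wave, see \cite{Fr,CL}. For each finite energy free wave $v$ on $\R\times\R^2$ there is $G\in L^2(\R\times S^1)$ such that
\begin{equation}\label{radfield}
r^{1/2}\nabla_{t,x}v(t,r\omega)-(1,-\omega)\,G(r-t,\omega)\to0\quad\text{in }L^2(dr\,d\omega)\text{ as }t\to\infty .
\end{equation}
Every $G\in L^2(\R\times S^1)$ arises in this way.

For bounded nondecreasing $\chi$ we have
$$
\frac d{dt}\int\chi(r-t)e\,dx=-\int\chi'(r-t)(e+u_tu_r)\,dx-\int\chi(r-t)Vuu_t\,dx .
$$
With \eqref{apriori} this gives, for $d\ge1$ and $A>0$,
\begin{align}
&\sup_{t\ge0}\int_{r>t+d}e\,dx+\int_{\R^2}g(|x|-d,x)\mathbf 1_{\{r>d\}}\,dx\les\int_{r>d}e(0)\,dx+d^{2-\beta},\label{ext}\\
&\int_0^\infty\!\!\int_{|r-t|<A}g\,dx\,dt<\infty .\label{flux}
\end{align}
The second term in \eqref{ext} is the flux through the cone $r=t+d$.

\begin{lemma}\label{lem:strip}
For every $A\ge1$, $\ \int_0^\infty\|\Box u(t)\|_{L^2(|r-t|<A)}\,dt<\infty$.
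\end{lemma}

\begin{proof}
The term $Vu$ is $O(t^{1-\beta})$ in this norm, so we need only consider $f(u)$. For $t>2A$ we use the coordinates $x_1=r$, $x_2=t\theta$ on the annulus $|r-t|<A$. All integrals below are over this annulus.

Put $I_k=\int|u|^k$ and $n(t)=\int g$. By \eqref{flux}, $n$ is integrable. Also
$$
\|\partial_1u\|_2\les1,\qquad \|\partial_2u\|_2^2+I_{p+1}\les n .
$$
On cells of bounded size, $u$ is bounded in $H^1$. The Gagliardo--Nirenberg inequality on these cells gives $I_{k'}\les I_k$ for $k'\ge k\ge1$.

Let $a=\frac32(p-1)$ and $b=\frac12(p+3)$, so that $a+b=2p$. As in Ladyzhenskaya's inequality,
$$
I_{2p}\les\int\sup_{x_1}|u|^a\,dx_2\cdot\int\sup_{x_2}|u|^b\,dx_1 .
$$
Since $p>5$, we have $2a-2\ge2p$ and $a\ge p+1$. The first factor is therefore
$$
\les I_{2a-2}^{1/2}\|\partial_1u\|_2+I_a\les I_{2p}^{1/2}+n .
$$
By H\"older's and Young's inequalities, the second factor is
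$$
\les I_{p+1}^{1/2}\|\partial_2u\|_2+t^{-1}I_b\les n+(n/t)^{\frac{p+3}{2(p+1)}}\les n+t^{-\frac{p+3}{p-1}} .
$$
It follows that $I_{2p}^{1/2}\les n+t^{-\frac{p+3}{p-1}}$, which is integrable at infinity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rad}]
Fix $A$ and let $d>A$ be large. Let $v$ have the same data as $u$ and solve
$$
\Box v=\mathbf 1_{\{-A<r-t<d\}}\Box u\qquad\text{for }t\ge0 .
$$
By Lemma~\ref{lem:strip}, $v$ is asymptotic to a free wave in $\dot H^1\times L^2$.

In $r>t+d$ the function $v$ is the free evolution of the data of $u$. By \eqref{ext}, the linear energy of $u-v$ in this region, and its flux through $r=t+d$, tend to zero as $d\to\infty$, uniformly in time. In $-A<r-t<d$ the difference $u-v$ solves the free equation with zero data, so its energy there is at most that flux. Hence
$$
\sup_{t\ge0}\|\nabla_{t,x}(u-v)(t)\|_{L^2(r>t-A)}\to0\qquad\text{as }d\to\infty .
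$$
By \eqref{radfield}, the function $(t+\sigma)^{1/2}\nabla_{t,x}u(t,(t+\sigma)\omega)$ therefore converges in $L^2((-A,\infty)\times S^1)$ as $t\to\infty$. The limit has the form $(1,-\omega)G(\sigma,\omega)$. Since $A$ is arbitrary and the energy is bounded, $G\in L^2(\R\times S^1)$. The free wave $u_L$ with radiation field $G$ satisfies \eqref{outside}.

Now assume \eqref{weight}. We may suppose that $\kappa<\min(2,\beta-2)$. By \eqref{ext}, $\int_{r>t+d}e\,dx\les d^{-\kappa}$. Integrating $u_r$ from infinity over dyadic ranges of $r-t$, we find
\begin{equation}\label{circ}
\int_{S^1}u^2\,d\theta\les r^{-1}(r-t)^{1-\kappa},\qquad r\ge t+1 .
\end{equation}

Fix $1<\gamma<\min(\kappa,1+2\ell)$ and let $T\ge1$. We apply Lemma~\ref{lem:mult} on $[0,t_2]$ with
$$
\alpha=\min(r,M)^\gamma\,\eta\Big(\frac{t-r}T\Big),
$$
where $\eta$ is nonincreasing, equal to one on $(-\infty,2]$ and to zero on $[3,\infty)$. We claim that the right side of the lemma is $O(T)$, uniformly in $M$ and $t_2$.

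The initial term containing $g$ is bounded by \eqref{weight}. The term containing $\la x\ra^{1-\beta}$ is $O(T)$ because $\gamma<\beta-2$. For the terms containing $\mu$ we distinguish three regions.
\begin{itemize}
\item On $r\ge t+1$ we use $\mu\le r^{-2}u^2$, \eqref{circ} and $\gamma<\kappa$. The contribution is $O(1)$.
\item On $1\le r\le t+1$ we use $\mu\le r^{-2-2\ell}$ and $\gamma<1+2\ell$. For fixed $r$ the time interval has length $O(T)$, and so does the range of $r$ for fixed $t$. The contribution is $O(T)$.
\item On $r\le1$ we use $\int_{r<1}r^{\gamma-3}u^2\,dx\les1$, which holds since $\gamma>1$. The contribution is $O(T)$.
\end{itemize}
This proves the claim. Letting $M,t_2\to\infty$, we conclude that
\begin{equation}\label{rp}
\int_0^\infty\!\!\int_{t-r<2T}r^{\gamma-1}g\,dx\,dt\les T .
\end{equation}

Let $\chi$ be nondecreasing, zero on $(-\infty,1]$ and one on $[2,\infty)$, and put $\mathcal I(t)=\int\chi(\frac{t-r}T)e_V\,dx$. By \eqref{energy},
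$$
\mathcal I'(t)\le\frac CT\int_{T<t-r<2T}(g+|V|u^2)\,dx .
$$
For $t\ge3T$ we have $r\ge T$ in this integral. So \eqref{rp} and \eqref{apriori} give
$$
\sup_{t\ge3T}\mathcal I(t)\le\mathcal I(3T)+C\big(T^{1-\gamma}+T^{2-\beta}\big).
$$
By Proposition~\ref{prop:far}, $\mathcal I(3T)\to E_\infty$ as $T\to\infty$. Subtracting \eqref{Einf} with $c=\frac12$ gives \eqref{middle}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:all}]
Proposition~\ref{prop:rad} gives \eqref{outside}, and Corollary~\ref{cor:dens} gives \eqref{inside} along $\mathcal T$. The corollary also shows that $\Omega$ contains a steady state. If all steady states are nondegenerate, Proposition~\ref{prop:nondeg} then gives \eqref{inside} for all times, with a fixed $\phi$.

For \eqref{full} we split the plane into three regions. In $r<t/2$ we use \eqref{inside}, and in $r>t-A$ we use \eqref{outside}. In between we use \eqref{middle} and let $A\to\infty$. In this splitting, the energy of $u_L$ in $r<t-A$ is small for large $A$ and $t$ by \eqref{radfield}. The energy of the steady states in $r>t/2$ tends to zero uniformly by \eqref{Utail}.
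\end{proof}

\begin{thebibliography}{99}

\bibitem{ASc} S. Alexakis and V. Schlue, \emph{Non-existence of time-periodic vacuum space-times}, J. Differential Geom. 108 (2018).

\bibitem{AS} S. Alexakis and A. Shao, \emph{Global uniqueness theorems for linear and nonlinear waves}, J. Funct. Anal. 269 (2015).

\bibitem{Be} M. Beceanu, \emph{Decay estimates for the wave equation in two dimensions}, J. Differential Equations 260 (2016).

\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.

\bibitem{CMV} X.-Y. Chen, H. Matano and L. V\'eron, \emph{Anisotropic singularities of solutions of nonlinear elliptic equations in $\R^2$}, J. Funct. Anal. 83 (1989).

\bibitem{CKK} A. Comech, A. Komech and E. Kopylova, \emph{Attractors of Hamiltonian nonlinear partial differential equations}, arXiv:2212.14152.

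\bibitem{CKS} R. C\^ote, C. Kenig and W. Schlag, \emph{Energy partition for the linear radial wave equation}, Math. Ann. 358 (2014).

\bibitem{CL} R. C\^ote and C. Laurent, \emph{Concentration close to the cone for linear waves}, Rev. Mat. Iberoam. 40 (2024).

\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, XVIth International Congress on Mathematical Physics, World Scientific, 2010.

\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017).

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).

\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamics of threshold solutions for energy-critical wave equation}, Int. Math. Res. Pap. (2008).

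\bibitem{EG} M. B. Erdo\u{g}an and W. R. Green, \emph{A weighted dispersive estimate for Schr\"odinger operators in dimension two}, Comm. Math. Phys. 319 (2013).

\bibitem{Fr} F. G. Friedlander, \emph{Radiation fields and hyperbolic scattering theory}, Math. Proc. Cambridge Philos. Soc. 88 (1980).

\bibitem{GK} Y. Giga and R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{G} W. R. Green, \emph{Time decay estimates for the wave equation with potential in dimension two}, J. Differential Equations 257 (2014); arXiv:1307.2219.

\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38 (2025).

\bibitem{JLSX} H. Jia, B. Liu, W. Schlag and G. Xu, \emph{Global center stable manifold for the defocusing energy critical wave equation with potential}, Amer. J. Math. 142 (2020).

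\bibitem{JLX} H. Jia, B. Liu and G. Xu, \emph{Long time dynamics of defocusing energy critical $3+1$ dimensional wave equation with potential in the radial case}, Comm. Math. Phys. 339 (2015).

\bibitem{LL} L. D. Landau and E. M. Lifshitz, \emph{Quantum Mechanics: Non-relativistic Theory}, 3rd ed., Pergamon, 1977.

\bibitem{Sc} W. Schlag, \emph{Dispersive estimates for Schr\"odinger operators in dimension two}, Comm. Math. Phys. 257 (2005).

\bibitem{Sh1} R. Shen, \emph{Inward/outward energy theory of non-radial solutions to 3D semi-linear wave equation}, Adv. Math. 374 (2020).

\bibitem{Sh2} R. Shen, \emph{Exterior scattering of non-radial solutions to energy subcritical wave equations}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{WY} D. Wei and S. Yang, \emph{On the global behaviors for defocusing semilinear wave equations in $\R^{1+2}$}, Anal. PDE 16 (2023).

\end{thebibliography}

\end{document}
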